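\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator*{\osc}{osc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
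\numberwithin{equation}{section}

\begin{document}
\title{Exponential mixing of vorticity by the Euler equations\\ in a stirred planar domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a periodic motion of the walls of a bounded planar domain with three holes under which an ideal fluid mixes its own vorticity completely. Every small real-analytic vorticity that has mean zero and vanishes on the boundary converges weakly to zero at an exponential rate, and the velocity converges uniformly and exponentially to a time-periodic potential flow. No body force, viscosity or randomness is present. Each of these Euler flows also mixes passive scalars exponentially and dissipates them in time $O(|\log\nu|^2)$. The proof follows particle trajectories and propagates analyticity along the unstable leaves of the nonlinear flow. Hyperbolicity degenerates where the fluid separates from a wall, and a scale-by-scale mixing estimate compensates for this.
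\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

Let an ideal incompressible fluid fill a bounded planar domain $\Omega_t$ whose walls move in a prescribed, time-periodic way. Its velocity $U$ and vorticity $\omega$ obey the Euler equations
\begin{equation}\label{eq:euler}
\begin{cases}
\partial_t\omega+U\cdot\nabla\omega=0,\qquad U=U_*+\nabla^\perp\psi,\qquad \Delta\psi=\omega,\\
\omega|_{t=0}=\omega_0 .
\end{cases}
\end{equation}
Here $U_*$ is the potential flow driven by the walls and $\psi$ is constant on each wall. We take $\omega_0$ with mean zero and set the circulation around each wall to zero. A scalar $g$ carried by the fluid, with diffusivity $\nu\ge0$, solves
\begin{equation}\label{eq:ADE}
\partial_t g+U\cdot\nabla g=\nu\Delta g ,
\end{equation}
with no-flux boundary conditions when $\nu>0$. We ask whether solutions of \eqref{eq:euler} can mix the whole domain exponentially fast, with the vorticity among the quantities being mixed.

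Much is known about \eqref{eq:ADE} for a prescribed velocity. Shear flows homogenize the scalar along streamlines on time scales that are typically powers of $\nu$. Gardner, Liss and Mattingly \cite{GLM} obtain these time scales by comparing particle trajectories, and their paper is the starting point of this one. Complete mixing at an exponential rate is known for a time-periodic Lipschitz flow on $\T^2$ \cite{ELM,LM}, for a smooth steady flow on $\T^3$ \cite{JZ}, and for the randomly forced Navier--Stokes equations \cite{BBPS}. In these results the mixed quantity does not act on the flow.

For the vorticity itself, mixing leads to \emph{inviscid damping}, the relaxation of the velocity without dissipation. Nonlinear inviscid damping was proved near Couette flow by Bedrossian and Masmoudi \cite{BM} and near monotone shear flows in \cite{IJ,MZ}. See \cite{HIZ} for vorticity that reaches the walls. The perturbations in these works are Gevrey regular, the rates are algebraic, and the average along streamlines is never mixed. In an unbounded channel, damping can also occur because vorticity escapes to infinity \cite{GL}.

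Moving walls give a natural way to do better. Boyland, Aref and Stremler \cite{BAS} observed that three stirrers tracing a pseudo-Anosov braid force exponential stretching of material lines. Boyland \cite{Boy1,Boy2} deduced that the vorticity gradient then grows exponentially for generic solutions of \eqref{eq:euler}. These are the earlier results closest to our setting. Being topological, they do not exclude unmixed islands and do not identify a limit. The closest result in spirit is due to Chaubet, Han-Kwan and Rivi\`ere \cite{CHR}, who prove exponential relaxation for Vlasov equations on closed manifolds with Anosov geodesic flow and smooth interaction kernel.

We prove that for a suitable periodic motion of the walls, $U_*$ is nonlinearly asymptotically stable in a class of analytic perturbations, and the vorticity is mixed completely at an exponential rate (Theorem~\ref{thm:main}). To our knowledge, this is the first result of its kind for the unforced Euler equations in a bounded planar domain.

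The period map of our flow is close to a hyperbolic toral automorphism in which four fixed points have been blown up into walls. Arroyo and Pujals \cite{AP} showed that blow-ups of a similar kind are robustly transitive in the $C^2$ topology, while no surface map with boundary is robustly transitive in $C^1$. This points to the main difficulty. Second derivatives of the velocity induced by $\omega$ grow exponentially, so the nonlinearity is at best $C^1$-small. We use instead that the solution stays regular along the unstable leaves of the nonlinear flow. This is a version of Chemin's striated regularity \cite{Chemin}, uniform in time. Stretching increases the radius of analyticity along a leaf, which pays for the derivatives lost to the nonlinearity, as in the work of Duchon and Robert on vortex sheets \cite{DR}.

This gain disappears near the points where fluid separates from a wall. The leaves there are scale invariant, and a particle can spend arbitrarily many periods nearby. The Biot--Savart law can also produce a logarithmically large strain. We show that after $k$ periods essentially one scale $\rho_k\approx e^{-ck}$ matters at such a point. At larger scales the vorticity is already mixed. At smaller scales the fluid comes from the immediate vicinity of the wall, where $\omega_0$ is small. The nonlinear effects therefore decay geometrically away from $\rho_k$, and their sum along each passage is small.

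\subsection*{Organization of the paper}

Section~\ref{sec:results} contains the results. Section~\ref{sec:reduction} describes the stirring and rewrites \eqref{eq:euler} as a sequence of maps. Section~\ref{sec:leaves} propagates analyticity along the leaves, and Section~\ref{sec:mixing} deduces the mixing estimates. Section~\ref{sec:proofs} controls the nonlinearity over one period and closes the induction. Three auxiliary lemmas are proved in Appendix~\ref{app}.

\section{Assumptions and main results}\label{sec:results}

\begin{definition}[Stirring protocol]
Let $\Omega\subset\R^2$ be a bounded domain with analytic boundary. A stirring protocol is a smooth family of area-preserving embeddings $\varphi_t\colon\overline\Omega\to\R^2$, with $\varphi_0=\id$, such that $\Omega_t=\varphi_t(\Omega)$ and $U_*=(\partial_t\varphi_t)\circ\varphi_t^{-1}$ are $1$-periodic in $t$ and $U_*$ is a gradient. We also require $\varphi_t$ to be real analytic on $\overline\Omega$, uniformly for $t\in[0,1]$.
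\end{definition}

The field $U_*$ is determined by the motion of the walls through a Neumann problem, and it solves the Euler equations. For smooth $\omega_0$, problem \eqref{eq:euler} has a unique global smooth solution (see \cite{HH} for moving domains).

\begin{assumption}\label{ass}
The function $\omega_0\colon\overline\Omega\to\R$ has mean zero and vanishes on $\partial\Omega$. It extends holomorphically to the $\sigma$-neighborhood of $\overline\Omega$ in $\mathbb C^2$, where it is bounded by $\epsilon$.
\end{assumption}

We write $H^{-1}$ for the dual of $H^1$.

\begin{theorem}\label{thm:main}
There exist a domain $\Omega$ with three holes, a stirring protocol, and $c>0$ with the following property. For every $\sigma>0$ there are $\epsilon_0,C>0$ such that, if Assumption~\ref{ass} holds with $\epsilon\le\epsilon_0$, then the solution of \eqref{eq:euler} satisfies, for all $t\ge0$,
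\[
\|\omega(t)\|_{H^{-1}}+\|U(t)-U_*(t)\|_{L^\infty}\le C\epsilon e^{-ct},\qquad \|\nabla(U-U_*)(t)\|_{L^\infty}\le C\epsilon .
\]
\end{theorem}

\begin{theorem}\label{thm:scalar}
Let $U$ be any solution from Theorem~\ref{thm:main} and let $g$ be a mean-zero solution of \eqref{eq:ADE}. There are $c,C>0$, independent of $g$ and $\nu$, such that for $0\le t_0\le t$,
\begin{align*}
\|g(t)\|_{H^{-1}}&\le Ce^{-c(t-t_0)}\|g(t_0)\|_{H^1} &&\text{if }\nu=0,\\
\|g(t)\|_{L^2}&\le Ce^{-c(t-t_0)/|\log\nu|^2}\|g(t_0)\|_{L^2} &&\text{if }0<\nu\le\tfrac12 .
\end{align*}
\end{theorem}

\begin{remark}
Enstrophy is conserved, so all of it moves to small scales. For every nonzero datum in Theorem~\ref{thm:main}, $\|\nabla\omega(t)\|_{L^2}$ grows exponentially, and the sequence $\omega(k)$, $k\in\mathbb N$, has no subsequence that converges in $L^2$.
\end{remark}

\begin{remark}
By rescaling time, a datum satisfying Assumption~\ref{ass} with any $\epsilon$ is mixed once the same protocol is run fast enough. The theorems also persist under small changes of the protocol, since we use only that $\varphi_1$ is $C^{10}$-close to a fixed map.
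\end{remark}

\begin{remark}
Our walls are flexible and change shape during each period. We do not treat rigid stirrers, non-analytic data, or vorticity that is nonzero on the walls. The time scale $|\log\nu|^2$ is an upper bound that we do not expect to be sharp.
\end{remark}

\section{Reduction to a sequence of maps}\label{sec:reduction}

\subsection{The model map}

Let $A$ be a large power of $\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$, acting on $\T^2=\R^2/\mathbb Z^2$. In orthonormal eigencoordinates, $A(u,s)=(\Lambda u,s/\Lambda)$ with $\Lambda$ large. The map $A$ fixes the four points with $\xi=-\xi$. Let $r$ be the distance to these points and let $y=r^2/2$. Near each of them write
\[
u=\sqrt{2y}\cos x,\qquad s=\sqrt{2y}\sin x .
\]
These coordinates preserve area. Replacing each of the four points by the circle $\{y=0\}$, called a \emph{wall}, gives a compact analytic surface $\Sigma$. The map $A$ is an analytic diffeomorphism of $\Sigma$, since $(x^+,y^+)=A(x,y)$ satisfies
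\begin{equation}\label{eq:model}
\tan x^+=\Lambda^{-2}\tan x,\qquad y^+=y(\Lambda^2\cos^2x+\Lambda^{-2}\sin^2x).
\end{equation}
Its fixed points on a wall are the \emph{separation points} $\sin x=0$, which attract along the wall, and the \emph{attachment points} $\cos x=0$, which repel along it.

The quotient $M=\Sigma/\{\pm1\}$ is a sphere with four boundary circles. By analytic approximation and Moser's argument \cite{Moser}, it has an analytic area-preserving embedding in $\R^2$. We call the image $\overline\Omega$ and identify it with $M$. Objects on $M$ are lifted to $\Sigma$ without comment, and a separation point under discussion is placed at $(x,y)=0$.

\begin{lemma}\label{lem:protocol}
For every $l$ there are stirring protocols with $\varphi_1$ arbitrarily close to $A$ in $C^l(\overline\Omega)$.
\end{lemma}

A small vector $p\in\R^4$ labels one point on each wall of $M$ by its $x$-coordinate. Fix an analytic family $\Theta_p$ of analytic area-preserving diffeomorphisms of $M$, with $\Theta_0=\id$, that send the separation points to $p$. Time-one maps of a four-dimensional space of Hamiltonians vanishing on $\partial M$ provide such a family. Given $\delta>0$, apply Lemma~\ref{lem:protocol} and change the identification of $M$ with $\overline\Omega$ by a suitable $\Theta_p$. We obtain a protocol for which
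\[
F=\varphi_1\ \text{ fixes the separation points and }\ \|F-A\|_{C^{10}}\le\delta .
\]
On each wall, let $e^{-\lambda'}$ and $e^{\lambda}$ be the multipliers of $F$ along the wall at its attracting and repelling fixed points. Set $\kappa=2/\lambda+1/\lambda'$, which is close to $3/(2\log\Lambda)$.

\subsection{A frame that follows the separation points}

Fix an integer $k\ge0$. For $t\in[0,1]$, the function $\omega(k+t)\circ\varphi_t$ on $M$ is transported by the flow $\mathsf g_t$ of the Hamiltonian $\psi(k+t)\circ\varphi_t$. The particle map over this period is $F\circ\mathsf g_1$. Let $p_k$ be the positions at time $k$ of the particles that start at the separation points, and let $p_{k,t}=\mathsf g_t(p_k)$. As long as these are small, put
\[
G_{k,t}=\Theta_{p_{k,t}}^{-1}\mathsf g_t\Theta_{p_k},\quad G_k=G_{k,1},\quad F_k=\Theta_{p_{k+1}}^{-1}F\Theta_{p_{k,1}},\quad T_k=F_kG_k,\quad \omega_k=\omega(k)\circ\Theta_{p_k}.
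\]
These maps preserve area and fix the separation points, and $\omega_{k+1}\circ T_k=\omega_k$.

From now on, $\psi$ denotes the Hamiltonian of $t\mapsto G_{k,t}$ and $v=\nabla^\perp\psi$. It has the form
\begin{equation}\label{eq:BS}
\psi=\psi_D+H,\qquad \cL\psi_D=\omega_k\circ G_{k,t}^{-1},\qquad \psi_D|_{\partial\Sigma}=0 .
\end{equation}
Here $\cL=\dv(a\nabla\,\cdot\,)$ is the pulled-back Laplacian, whose coefficients are uniformly elliptic and uniformly analytic. The function $H$ is analytic and constant on each wall. It is the sum of the Hamiltonian of the moving frame and the harmonic correction that restores zero circulation. That correction is determined by the integrals of the vorticity against the harmonic measures of the walls, and $\partial_tp_{k,t}$ is the induced velocity at the marked particles. Hence, with $\|H\|$ the supremum over a fixed complex neighborhood,
\begin{equation}\label{eq:H}
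\|H\|+|\partial_tp_{k,t}|\le C_*\Big(\|\omega_k\circ G_{k,t}^{-1}\|_{H^{-1}}+\max_{\text{separation points}}|\nabla\psi_D|\Big).
\end{equation}

\medskip\noindent\textbf{Constants.} We first fix $\Lambda$ and then the geometric constants of Section~\ref{sec:leaves}. The letters $c,C$ and the notation $O(\cdot)$, $\approx$ involve only these. Next come $\delta$ and the protocol, followed by small parameters $\gamma$, $\eta\le\gamma/30$, $R$ and $\epsilon$, in this order. A constant $C_*$ may depend on $\sigma$ and on all of these parameters except $\epsilon$. No constant depends on $k$.

\section{Analyticity along the leaves}\label{sec:leaves}

\subsection{Length scales}

Fix a smooth concave function $\mathsf s$ on $[0,\infty)$ that equals $\sin t$ near $0$ and $1$ for $t\ge2$. For a large constant $K$ define
\[
\br=\mathsf s(Kr),\qquad \rho=\mathsf s\Big(K\big(y+\sqrt{y^2+\sin^2x}\big)\Big),
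\]
both extended by $1$ away from the walls. Thus $\rho$ is comparable to the distance to the separation points. By \eqref{eq:model} and concavity, everywhere on $\Sigma$ except at the separation points,
\begin{equation}\label{eq:strict}
\br\circ A/\br<\Lambda,\qquad \rho/\rho\circ A<\Lambda^2 .
\end{equation}
At time $k$ we set
\[
n=k+\kappa\log\rho,\qquad \beta=\eta e^{-\eta|n|},\qquad \fg=\sqrt\rho+\beta+\frac y\rho\,\mathbf 1_{\{\rho<1,\ y\le|x|\}} .
\]
The scale $\rho_k$ of the introduction is the one where $n=0$.

We now build a slowly varying factor $f$ that decreases along trajectories near the separation points. Let $\vartheta$ be smooth on $[0,\infty)$, with $\vartheta(0)=1$, $\vartheta'<0$ on $[0,2)$, $\vartheta(1/2)\geq1/2$, and $\vartheta=-1$ on $[2,\infty)$. Let $\chi$ be a cutoff to a small neighborhood of the separation points. With $C_1$ large and then $c_0$ small, define
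\[
\log f=c_0\,\chi\,\vartheta(y/|x|)\big(C_1+\sqrt\rho+\tanh(\eta n/2)\big),\qquad \ell=\br f .
\]

We use three kinds of charts centered at an interior point $\xi$, with the scales frozen at $\xi$:
\begin{itemize}
\item the \emph{Whitney chart} $(x/\rho,\,y/\rho)$, on a \emph{Whitney ball} of radius $c\rho$ intersected with $\Sigma$;
\item the \emph{logarithmic chart} $(x/\rho,\,\log y)$;
\item the \emph{flat chart} $(\hat u,\hat s)=(u/\ell,\,s/(\br\rho))$.
\end{itemize}
Away from the walls, the first two are replaced by $(u,s)$. Since
\[
r\partial_u=-\sin x\,\partial_x+2y\cos x\,\partial_y,\qquad r\partial_s=\cos x\,\partial_x+2y\sin x\,\partial_y ,
\]
the logarithmic and flat charts are related by uniformly bounded biholomorphisms on complex balls of a fixed radius. The field $Z=\br\partial_u$ is smooth on $\Sigma$ and tangent to the walls, and it has length $\approx1$ in Whitney charts.

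To parametrize the leaves, choose a function $\zeta(\xi,\xi')$, defined for $\xi'$ near $\xi$, with the following properties. It is uniformly smooth in Whitney charts, holomorphic in $\xi'$, and real for real arguments. At $\xi'=\xi$ it satisfies $\zeta=0$ and $d_{\xi'}\zeta(fZ)=1$. Near a separation point it is a $\xi$-dependent multiple of a convex combination of
\begin{equation}\label{eq:logs}
-\log(x'/x)\qquad\text{and}\qquad\tfrac12\log(y'/y),
\end{equation}
using only the first when $y\le|x|/2$ and only the second when $y\ge|x|$.

\subsection{The inductive hypotheses}

The \emph{leaves at time $k$} are the images of the lines $\{s=\text{const}\}$ under $T_{k-1}\cdots T_0$. We write them as graphs $s=\Gamma(u)$, denote the slope field by $\theta$, and put $q=\partial_s\theta$. The conditional measure of area on a leaf is proportional to $\exp(\int q\,du)\,du$.

\begin{definition}\label{def:adm}
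Time $k$ is admissible if the following holds at every interior point $\xi$. The functions $\Gamma$, $q$ and $\omega_k$ on the leaf through $\xi$ continue holomorphically to the closed disc $D_\xi=\{|\zeta(\xi,\cdot)|\le R\}$ of the complexified leaf. On this disc, with the scales evaluated at $\xi$,
\[
|\partial_u^j\Gamma|\le\sqrt\delta\,\br\rho\,\ell^{-j}\quad(1\le j\le5),\qquad
|\partial_u^jq|\le\sqrt\delta\,\ell^{-j-1},\quad |\partial_u^j\omega_k|\le\epsilon\ell^{-j}\quad(0\le j\le3).
\]
\end{definition}

Time $0$ is admissible after $\epsilon$ is multiplied by a constant depending on $\sigma$. At an admissible time, let $\Phi_z(\xi)$ be the point of $D_\xi$ where $\zeta=z$. Let $X=\partial_z\Phi_z|_{z=0}$, and let $J_z=\det D\Phi_z$, where $D$ differentiates in $\xi$.

\begin{lemma}\label{lem:Phi}
In Whitney charts, $|X^i\partial_z^jD\Phi_z|\le C$ for $i\le1$, $j\le2$ and $|z|\le R$. The field $X$ is uniformly Lipschitz and tangent to the walls, and $|X|\approx1$.
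\end{lemma}

\begin{proof}
In a logarithmic chart the leaves are bounded in $C^5$ and make an angle $O(\sqrt\delta)$ with $Z$. The logarithm of their conditional density has four bounded derivatives. So in a Whitney chart they are graphs over the direction of $Z$ with the same bounds. Close to a wall we may use $x$ as the graph variable, and the bounds for $\log y$ imply those for $y/\rho$.

The derivative of the holonomy between two fibers of such a chart is the ratio of the conditional densities at its endpoints. Differentiating $\zeta(\xi,\Phi_z\xi)=z$ therefore expresses $D\Phi_z$ as a smooth function of the two endpoints, the two slopes, and this ratio. The operators $X$ and $\partial_z$ move the endpoints along one leaf, which gives the bounds. They hold for complex $z$ by holomorphic continuation of this formula.
\end{proof}

For a given base point $\xi$, let $L=\id$ if $n\ge0$. If $n<0$, let $L$ be the linear map $DG_k(0)$ in the coordinates $(x,y)$ at the nearby separation point.

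\begin{definition}\label{def:reg}
Suppose that time $k$ is admissible. Step $k$ is regular if:
\begin{itemize}
\item[(a)] $|p_{k,t}|\le\sqrt\epsilon\,e^{-\eta k}$ for $t\in[0,1]$.
\item[(b)] In Whitney charts, $\|G_k-\id\|_{C^1}+\|X(G_k-\id)\|_{C^{1/2}}\le\sqrt\epsilon$.
\item[(c)] $G_k\circ\Phi_z$ continues holomorphically to $|z|<R$ and is $2$-Lipschitz in $\xi$ in Whitney charts. For $|z|\le(1-\beta^2)R$, the points $L^{-1}G_k\Phi_z(\xi)$ and $\Phi_z(\xi)$ are within $\sqrt\epsilon\,\beta^{11}$ of each other in the logarithmic chart.
\end{itemize}
\end{definition}

\subsection{Propagation over one step}

Let $\tau$ be the map that $T_k$ induces from a leaf to its image, written in the variable $u$.

\begin{proposition}\label{prop:leaves}
If time $k$ is admissible and step $k$ is regular, then time $k+1$ is admissible and
\begin{equation}\label{eq:tau}
\tau'=\Lambda+O(\delta),\qquad |\tau''|\le C\delta\fg/\ell .
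\end{equation}
Moreover, $T_k^{-1}$ continues to a holomorphic map from $D_{T_k\xi}$ into $D_\xi$. In the parameters $z$, this map $h_\xi$ is bounded in $C^4$ and satisfies $\sup|h_\xi'|\le h_\xi'(0)^{1/2}\le1-c\fg$.
\end{proposition}

\begin{proof}
A superscript $+$ denotes evaluation at $\xi^+=T_k\xi$ and time $k+1$.

\textbf{Step 1} (normal form). Put $E=F_kL$, so that $T_k=E\circ L^{-1}G_k$. For small $R$, the analytic map $E$ is $O(\delta)$-close to $A$ in $C^{10}$ at all complex points under consideration. Near a separation point let $\Lambda_1^2=\partial_y(y\circ E)(0)$, and elsewhere let $\Lambda_1=\Lambda$. Write $E=A_1\circ E'$, where $A_1(u,s)=(\Lambda_1u,s/\Lambda_1)$. The map $E'$ preserves area and the wall. Hence, near a separation point,
\begin{equation}\label{eq:Eprime}
E'(x,y)=\big(x+O(\delta y+\delta\rho^2),\ y(1+O(\delta\rho))\big),
\end{equation}
and these bounds are preserved by $\rho\partial_x$ and $y\partial_y$.

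By Definition~\ref{def:reg}(c) and Cauchy's estimate, on $|z|\le(1-2\beta^2)R$ the displacement caused by $L^{-1}G_k$ has $C^5$ norm at most $C_*\sqrt\epsilon\,\beta\le\delta\beta$. On this disc, in the flat charts at $\xi$ and $\xi^+$, we obtain
\begin{equation}\label{eq:flat}
T_k(\hat u,\hat\Gamma(\hat u))=(\fa\hat u+e_1,\ \fb\hat\Gamma+e_2),\qquad \|e_1\|_{C^5}\le C\delta\fg,\quad \|e_2\|_{C^5}\le C\delta(\fg+y/\rho).
\end{equation}
Here $\fa=\Lambda_1\ell/\ell^+$ and $\fb/\fa=\Lambda_1^{-2}(\rho/\rho^+)(f^+/f)$. This gives \eqref{eq:tau}.

\textbf{Step 2} (the gain). We claim that
\begin{equation}\label{eq:gain}
\fa\ge1+c\fg,\qquad \fb/\fa\le1-c(\fg+y/\rho).
\end{equation}
Near a separation point,
\begin{equation}\label{eq:local}
x^+=\Lambda_1^{-2}x+O(\rho^2+\delta y+\delta\beta\rho),\qquad y^+=\Lambda_1^2y\,(1+O(\rho+\delta\beta)).
\end{equation}
Suppose that $\chi=\chi^+=1$. There are three cases.
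\begin{itemize}
\item If $y\le\Lambda^{-6}|x|$, which we call the \emph{incoming sector}, then $\rho^+\le\rho/2$, $n^+\le n-1$ and $\vartheta^+\ge1/2$. Also $\vartheta-\vartheta^+\ge cy/\rho$.
\item If $\Lambda^{-6}|x|\le y\le|x|$, then $\vartheta-\vartheta^+\ge c$, and the term with $C_1$ dominates.
\item If $y\ge|x|$, the \emph{outgoing sector}, then $\vartheta^+=-1$, $\rho^+\ge2\rho$ and $n^+\ge n+1$.
\end{itemize}
In each case $f^+\le(1-c\fg)f$. By \eqref{eq:local} we also have
\[
\br^+/\br=\Lambda_1(1+O(\rho+\delta\beta)),\qquad \rho^+/\rho\ge\Lambda_1^{-2}(1+cy/\rho-C\rho-C\delta\beta).
\]
Choose $\rho_*$ so small that the errors $O(\rho)$ are negligible compared with $c\sqrt\rho$ when $\rho\le\rho_*$. This proves \eqref{eq:gain} for $\rho\le\rho_*$. For $\rho\ge\rho_*$, it follows from \eqref{eq:strict} by compactness once $\delta$ is small. Indeed, $f^+\le f$ where $\chi=\chi^+=1$, and elsewhere $|\log f|$ is small by the choice of $c_0$.

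\textbf{Step 3} (the shape of the leaf). Let $\hat\tau=\fa\hat u+e_1$ and $\hat q=\ell q$. Transport and conservation of area give
\[
\hat\Gamma^+\circ\hat\tau=\fb\hat\Gamma+e_2,\qquad \hat q^+\circ\hat\tau=\frac{\hat q-\hat\tau''/\hat\tau'}{\hat\tau'},\qquad \omega_{k+1}\circ\hat\tau=\omega_k .
\]
By \eqref{eq:flat}, the derivative of order $j\ge1$ of $\hat\Gamma^+$ is $\fb\fa^{-j}\hat\Gamma^{(j)}+O(\delta(\fg+y/\rho))$. By \eqref{eq:gain} and $\delta\ll\sqrt\delta$, it is at most $\sqrt\delta$ in modulus. In the same way, the derivatives of order $j$ of $\hat q^+$ and $\omega_{k+1}$ are $\fa^{-j-1}\hat q^{(j)}+O(\delta\fg)$ and $\fa^{-j}\omega_k^{(j)}+O(\epsilon\delta\fg)$, with no error in the latter when $j=0$. So the bounds of Definition~\ref{def:adm} hold on the image of the disc $|z|\le(1-2\beta^2)R$.

\textbf{Step 4} (the size of the disc). We show that the derivative of $z\mapsto\zeta^+(\xi^+,T_k\Phi_z\xi)$ is $\fa^{1+o(1)}$, where the complex number $o(1)$ can be made uniformly small. For $\rho\ge\rho_*$ this derivative is $\fa(1+O(\sqrt\delta+R))$, which suffices.

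For $\rho\le\rho_*$ we use \eqref{eq:logs}. In the outgoing sector both parameters are multiples of $\log y$, and $T_k$ changes $\log y$ by a constant plus $O(\rho+\delta\beta)$ in $C^1$. In the incoming sector both are multiples of $\log|x|$, and the corresponding error is $O(\rho+\delta\fg)$. In between, $\fg\ge c$, and along an admissible leaf the differentials of the two functions \eqref{eq:logs} agree up to $O(\rho+\sqrt\delta)$ wherever both are used. In all cases the derivative is $(f/f^+)(1+O(\rho+\sqrt\delta\,\fg))$. This is $\fa^{1+o(1)}$ if $\rho_*$ and $\delta$ are small.

Since $\beta^2\le\eta\fg$, \eqref{eq:gain} and Rouch\'e's theorem show that the map is injective on $|z|\le(1-2\beta^2)R$ and that its image contains $|z|\le R$. Its inverse $h_\xi$ has the stated properties.
\end{proof}

\section{Mixing estimates}\label{sec:mixing}

Throughout this section, times $0,\dots,k$ are admissible and steps $0,\dots,k-1$ are regular.

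\subsection{Mixing on the whole domain}

Collapsing the walls, we regard the $T_i$ as homeomorphisms of $\T^2$ that are $C^0$-close to $A$. The seminorms below are adapted from those of Demers and Liverani \cite{DL}. See \cite{LM} for a related contraction estimate at large expansion.

\begin{proposition}\label{prop:mix}
Let $k_0\le k$, and let $\phi$ be a Lipschitz function on $\T^2$ with mean zero. Then, with $X$ taken at time $k_0$,
\[
\Big|\int g\;\phi\circ T_{k-1}\cdots T_{k_0}\Big|\le C2^{-(k-k_0)}\big(\|g\|_\infty+\|Xg\|_\infty\big)\|\phi\|_{\mathrm{Lip}} .
\]
\end{proposition}

\begin{proof}
Lift the leaves to $\R^2$ and discard the null set of leaves that meet a collapsed wall. The others are complete graphs with slope $O(\sqrt\delta)$. We have $|q|\le C\sqrt\delta/r$, so $\|q\|_{L^1}\le C\sqrt\delta$. In this proof $C_0$ denotes constants independent of $\Lambda$.

Let $w$ be a function of $u$ supported in a unit interval $I$, with mass $m=\|w\|_{L^1}$ and total variation $V$ on $\R$. Write $\phi_\Gamma(u)=\phi(u,\Gamma(u))$. For two leaves, let $\cE=\int_{3I}|\Gamma_1-\Gamma_2|$ be the area between them over the tripled interval. Define $\|\phi\|_i$ and $|\phi|_i$ as the best constants in
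\[
\Big|\int w\,\phi_\Gamma\Big|\le\|\phi\|_i\sqrt{mV},\qquad \Big|\int w\,(\phi_{\Gamma_1}-\phi_{\Gamma_2})\Big|\le|\phi|_i\,V\cE^\alpha ,
\]
over all such $w$ and all leaves at time $i$. The small exponent $\alpha$ is chosen in Step~1. Let $Y=\partial_u+\theta\partial_s$. A partition of unity and disintegration along the leaves give
\begin{equation}\label{eq:disint}
\Big|\int g\phi\Big|\le C_0\|\phi\|_i\big(\|g\|_{L^1}+\|\dv(gY)\|_{L^1}\big).
\end{equation}
Since $1/r$ is integrable, the last factor is at most $C(\|g\|_\infty+\|Xg\|_\infty)$. Both seminorms are at most $C\|\phi\|_{\mathrm{Lip}}$. It therefore suffices to prove, for mean-zero $\phi$ with $\|\phi\|_{i+1}+|\phi|_{i+1}=1$, that
\begin{equation}\label{eq:contract}
\|\phi\circ T_i\|_i+|\phi\circ T_i|_i\le\tfrac12 .
\end{equation}

On a unit piece of leaf, $\int\fg\,du/\ell\le C$. Away from the separation points this holds because $du/\ell$ is comparable to arclength in $\Sigma$. Near them, in the parameter $\int du/\ell$, the function $\log y$ increases at a rate $\approx1$, and $\log|x|$ decreases at a rate $\approx1$ while $y\le|x|$. So each term of $\fg$ has a bounded integral. By \eqref{eq:tau}, the image density $w_*=(w/\tau')\circ\tau^{-1}$ has mass $m$, support of length at most $2\Lambda$, and variation at most $C_0V/\Lambda$.

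\textbf{Step 1} (pairs of leaves). By Lemma~\ref{lem:Phi} and Definition~\ref{def:reg}(b), the functions $u\circ T_i$ and $\tau'=Y(u\circ T_i)$ are $\frac12$-H\"older on $\{r\ge r_0\}$ with constant $Cr_0^{-C_0}$. They are everywhere within $C\delta$ of $\Lambda u$ and $\Lambda$. If $\cE\le1$, the two leaves are within $C\sqrt\cE$ of each other over $I$. Taking $r_0$ to be a small power of $\cE$, we find $\alpha>0$, independent of $\Lambda$, such that
\[
\|\tau_1-\tau_2\|_{L^\infty(I)}+\|\tau_1'-\tau_2'\|_{L^1(I)}\le C\min(\delta,\cE^{4\alpha}).
\]
The two image densities thus differ in $L^1$ by at most $CV\min(\delta,\cE^{4\alpha})$. Replacing the second by the first costs at most $C\delta^{1/4}V\cE^\alpha$.

Cut the common density into at most $3\Lambda$ unit pieces, each of variation at most $C_0V/\Lambda$. Since $T_i$ preserves area, the corresponding areas satisfy $\sum\cE_j\le3\cE$. H\"older's inequality gives
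\[
|\phi\circ T_i|_i\le C_0\Lambda^{-\alpha}+C\delta^{1/4}.
\]

\textbf{Step 2} (long leaves). At time $i+1$, let $\bar\phi(\xi)=\int_0^1\phi(e^{tY}\xi)\,dt$. The definitions give $|\bar\phi|\le C_0$ and
\[
|\bar\phi(\xi)-\bar\phi(\xi')|\le C_0\big(|\xi-\xi'|+C\sqrt\delta\big)^\alpha .
\]
Let $g_t$ be the density of the image of area under $e^{tY}$. Then $\|g_t-1\|_{L^1}\le\|q\|_{L^1}$ for $0\le t\le1$. The function $g=\int_0^1(g_t-1)\,dt$ satisfies $\dv(gY)=1-g_1-q$. So \eqref{eq:disint} gives $|\int\bar\phi|=|\int g\phi|\le C\sqrt\delta$.

The linear flow of $\partial_u$ on $\T^2$ is uniquely ergodic and does not depend on $\Lambda$. A piece of leaf of length $l=\lceil\sqrt\Lambda\rceil$ stays within $C\sqrt\delta$ of one of its orbits. Hence the average of $\bar\phi$ over any such piece is uniformly $o(1)$, if $\Lambda$ is large and then $\delta$ is small. The same holds for the average of $\phi$, which differs from it by at most $C_0/l$.

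\textbf{Step 3} (single leaves). Replace $w_*$ by its averages on consecutive intervals of length $l$. By Step~2, the resulting step function contributes at most $o(1)m\le o(1)\sqrt{mV}$. The unit pieces of the remainder have total mass at most $2m$ and total variation at most $C_0lV/\Lambda$. By the Cauchy--Schwarz inequality they contribute at most $C_0\Lambda^{-1/4}\sqrt{mV}$. With Step~1, this proves \eqref{eq:contract}.
\end{proof}

A function of norm one in $H^1(\Sigma)$ is within $C\varepsilon^c$ in $L^2$ of a function with Lipschitz norm at most $1/\varepsilon$ on $\T^2$. Proposition~\ref{prop:mix} therefore gives, for mean-zero $g$,
\begin{equation}\label{eq:Hminus}
\|\omega_k\|_{H^{-1}}\le C\epsilon e^{-ck},\qquad \|g\circ(T_{k-1}\cdots T_{k_0})^{-1}\|_{H^{-1}}\le Ce^{-c(k-k_0)}\|g\|_{H^1}.
\end{equation}

\subsection{Mixing at each scale near a separation point}

The next estimate has to hold on the whole disc $|z|\le R$, since we can afford to lose almost none of the radius.

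\begin{proposition}\label{prop:local}
There is a small $\gamma>0$, depending only on $\Lambda$ and the geometric constants, such that for every Whitney ball $B$ at time $k$ and every $|z|\le R$,
\[
\|J_z\,\omega_k\circ\Phi_z\|_{W^{-1,4}(B)}\le C_*\epsilon\,e^{-4\gamma|n|}.
\]
The norm is computed in the Whitney chart.
\end{proposition}

\begin{proof}
We may assume that $N=|n|$ is large. For $\xi=\xi_k\in B$, let $\xi_i=T_i^{-1}\xi_{i+1}$ be its past. Subscripts on $x,y,\rho$ refer to this orbit.

\textbf{Step 1} (neighboring leaves). Let $I_k$ be a short segment from $\xi_k$, uniformly transverse to $X$. For $i<k$, let $I_i$ be the segment from $\xi_i$, orthogonal to $X$, that crosses the preimages of the same leaves. Let $d_i$ be its length in the Whitney chart. For $k'\le k$ put
\[
S=\sum_{i=k'}^k\sqrt{d_i},\qquad \Pi=\prod_{i=k'}^{k-1}h_{\xi_i}'(0).
\]
Since $Xu\approx\br$ and $\tau'\ge2$,
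\begin{equation}\label{eq:Pi}
\Pi\le C2^{-(k-k')}/\br(\xi_{k'}).
\end{equation}
Suppose that all the $d_i$ are small. We claim that the leaf correspondence $I_{k'}\to I_k$ has distortion at most $e^{C_*S}$, and that
\begin{equation}\label{eq:compare}
\osc_{I_k}J_z\le C_*(S+\sqrt\Pi),\qquad \Big|\avg_{I_k}\omega_k\circ\Phi_z-\avg_{I_{k'}}\omega_{k'}\Big|\le C_*\epsilon(S+\sqrt\Pi).
\end{equation}

By Definition~\ref{def:reg}(c), $h_\xi$ is a Lipschitz function of $\xi$ in the supremum norm. It is bounded in $C^4$, so it is a $\frac12$-H\"older function of $\xi$ in $C^2$. The correspondence $I_i\to I_{i+1}$ is $T_i$ followed by a slide of length $O(d_i)$ along the leaves. The first map multiplies the flux of $X$ by $h_\xi'(0)$. The second multiplies it by $1+O(d_i)$, because $X$ is Lipschitz. This proves the distortion bound.

Let $\fj_\xi(z)\,dz$ be the conditional measure on the leaf through $\xi$, normalized by $\fj_\xi(0)=1$. Put $\fq_\xi=\partial_z\log\fj_\xi$. Conservation of area, and differentiation of $\zeta(\xi,\Phi_z\xi)=z$ along $X$, give
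\[
\fq_{T_i\xi}=h_\xi'\,\fq_\xi\circ h_\xi+h_\xi''/h_\xi',\qquad J_z(\xi)=-\fj_\xi(z)\,(X\cdot\nabla_\xi\zeta)(\xi,\Phi_z\xi).
\]
By admissibility, $\fq_\xi$, $\partial_z\fq_\xi$ and $X\fq_\xi$ are bounded. So the oscillation $O_i$ of $\fq_\xi$ over $\xi\in I_i$, measured uniformly in $z$, satisfies
\[
O_{i+1}\le h_{\xi_i}'(0)^{1/2}O_i+C_*\sqrt{d_i}.
\]
This gives the first bound in \eqref{eq:compare}. The supremum of $\epsilon^{-1}|\partial_z(\omega_i\circ\Phi_z)|$ over $I_i$ obeys the same recursion, so we may take $z=0$ in the second bound. That bound then follows from the distortion estimate, since each slide changes the vorticity by $O(\epsilon d_i)$.

\textbf{Step 2} (passage along a wall). Suppose that $\xi_{k_1}$ lies in the incoming sector and has $n\ge-C$. Going backward, the orbit leaves the separation point and follows the wall. After a bounded number of further steps it is near the repelling fixed point of $F$ on that wall. It stays there until $y$ exceeds a small constant $y_*$. Let $k'$ be the last time before $k_1$ at which $y>y_*$, or $0$ if there is none. The ratio $y_i/\rho_i$ varies geometrically near each of the two fixed points, so
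\begin{equation}\label{eq:sum}
\sum_{i=k'}^{k_1}\sqrt{y_i/\rho_i}\le C .
\end{equation}
Apply the distortion bound to the segments that join $\xi_i$ to the wall. It shows that the derivative of the leaf correspondence between times $i,i'\in[k',k_1]$ is within a factor $C_*$ of $(y_{i'}/\rho_{i'})/(y_i/\rho_i)$.

Next, the quantity
\[
\fn=n+\lambda^{-1}\log(y/\rho)=i+\lambda^{-1}\log y+(\lambda^{-1}+\lambda'^{-1})\log\rho
\]
varies by at most $C_*$ for $i\in[k',k_1]$. Indeed, near the separation point the increments of $\log y$ and $\log\rho$ are $\lambda'$ and $-\lambda'$, up to $O(\rho+y/\rho+\beta+e^{-\eta i})$. Near the repelling point they are $-\lambda$ and $0$, up to $O(e^{-\eta i})$ and a multiple of the distance to that point. These errors are summable along the passage, and the main terms cancel in $\fn$.

\textbf{Step 3} (the case $n=-N$). We show that $y_0\le C_*e^{-cN}$. Going backward, $n$ decreases while the orbit is in the outgoing sector. After a bounded number of further steps the orbit is in the incoming sector. After $j$ steps there, $n\le-N+Cj+C$ and $y/\rho\le Ce^{-cj}$. If time $0$ is reached during this process, the claim follows, because $n=\kappa\log\rho$ at time $0$.

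Otherwise the orbit reaches $|n|\le C$ with $\fn\le C-cN$. Step~2 and $\rho\ge cy$ then give $y_{k'}\le C_*e^{-cN}$. This forces $k'=0$ and proves the claim.

By Proposition~\ref{prop:leaves}, the values of $\omega_k$ on $D_\xi$ are among those of $\omega_0$ on $D_{\xi_0}$. Since $\omega_0$ vanishes on the wall, they are bounded by $C_*\epsilon e^{-cN}$.

\textbf{Step 4} (the case $n=N$). Now $k\ge N-C$. Let $j=\lfloor c'N\rfloor$, with $c'$ small, and let $d_k=C_2^{-j}$, with $C_2$ large and independent of $c'$. We claim that for all $\xi\in B$ outside a set of relative measure $C2^{-j/2}$, there is $k'\ge N/2$ such that
\begin{equation}\label{eq:kprime}
\br(\xi_{k'})\ge c2^{-j/2},\qquad S+\Pi\le C_*2^{-cj},\qquad C_*^{-1}C^{-j}\le d_{k'}\le C_*4^{-j}.
\end{equation}
We always discard the points with $y\le2^{-j}\rho$.

If $\rho\ge2^{-j/4}$, take $k'=k-j$. Discard the points with $\br(\xi_{k'})\le2^{-j/2}$, which have total area $O(2^{-j})$. The length $d_i$ changes by a bounded factor at each step, so \eqref{eq:kprime} follows from \eqref{eq:Pi}.

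If $\rho<2^{-j/4}$, discard the points with $|x|\le2^{-j}\rho$. The backward orbit enters the incoming sector at a time $k_1\ge k-Cj$, with $\fn\ge N-Cj$. Let $k'$ be as in Step~2. Near conservation of $\fn$ gives $k'\ge N/2$ and hence $y_{k'}>y_*$. Since $y_k\le C2^{-j/4}$, we have $k-k'\ge cj-C$. By Step~2 and the distortion bound, applied inductively, $d_i$ is within a factor $C_*C^j$ of $d_k\,y_i/\rho_i$ for $k'\le i\le k_1$. Now \eqref{eq:kprime} follows from \eqref{eq:sum} and \eqref{eq:Pi}.

Consider the box $Q=\{\Phi_z\xi':\xi'\in I_{k'},\ 0\le z\le d_{k'}\}$ at time $k'$. Its area is at least $C_*^{-1}C^{-j}$, and its perimeter in $\T^2$ is bounded. Proposition~\ref{prop:mix}, applied to a mollification of $\mathbf 1_Q$, gives $|\int_Q\omega_{k'}|\le C_*\epsilon2^{-k'/2}$. The averages of $\omega_{k'}$ over $Q$ and over $I_{k'}$ differ by $O(\epsilon d_{k'})$. If $c'$ is small, \eqref{eq:compare} now yields
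\[
\Big|\avg_{I_k}J_z\,\omega_k\circ\Phi_z\Big|\le C_*\epsilon e^{-cN}.
\]
Take the segments $I_k$ parallel and integrate over $\xi\in B$. This bounds the integral of $J_z\,\omega_k\circ\Phi_z$ against any function of Lipschitz norm one by $C_*\epsilon e^{-cN}$. Interpolation with the bound $|J_z\,\omega_k\circ\Phi_z|\le C\epsilon$ completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:scalar}}\label{sec:proofs}

We need two elliptic estimates, whose constants do not depend on $R$. Put $\mu=e^{-\gamma|n|}$. For a vector field $h$ and a distribution $g$, define
\[
[h]=\sup_B\frac1{\rho\mu}\Big(\avg_B|h|^4\Big)^{1/4},\qquad [g]_*=\sup_B\frac1\mu\|g\|_{W^{-1,4}(B)} .
\]
The suprema run over Whitney balls, and the last norm is taken in the Whitney chart. Note that $[\dv h]_*\le C[h]$.

\begin{lemma}\label{lem:weighted}
Let $w\in W_0^{1,4}(\Sigma)$ satisfy $[\cL w]_*\le1$. At each separation point there are a vector $\mathbf b$ and a matrix $\mathbf B$, with $|\mathbf b|\le C_*e^{-\gamma k}$ and $|\mathbf B|\le C_*$, such that
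\[
\big[\nabla w-\mathbf b\,\mathbf 1_{\{\rho<1\}}-\mathbf B\xi\,\mathbf 1_{\{n<0\}}\big]\le C_* .
\]
If $\nabla w$ has a first-order Taylor expansion at that point, then it is $\mathbf b+\mathbf B\xi$.
\end{lemma}

In a Whitney chart, let $\|g\|_{\cA(B)}=\|g\|_{L^\infty(B)}+\|Xg\|_{L^4(B)}$. This is an algebra norm. Let $\mathcal DW=(\dv W,\dv(aW^\perp))$, with the sign of $\perp$ here chosen so that $\mathcal D\nabla^\perp w=(0,\cL w)$.

\begin{lemma}\label{lem:divcurl}
If $W$ is tangent to the wall and $DW\in\cA(2B)$, then in the Whitney chart
\[
\|DW\|_{\cA(B)}\le C_*\big(\|\mathcal DW\|_{\cA(2B)}+\|W\|_{L^4(2B)}\big).
\]
\end{lemma}

\begin{proposition}\label{prop:step}
Assume the hypotheses of Section~\ref{sec:mixing} and $|p_k|\le\frac12\sqrt\epsilon\,e^{-\eta k}$. Then step $k$ is regular, $\|\nabla v\|_\infty\le C_*\epsilon$ during this step, and $|p_{k+1}|\le\frac12\sqrt\epsilon\,e^{-\eta(k+1)}$.
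\end{proposition}

\begin{proof}
For real $z$, put $\Xi=G_{k,t}\circ\Phi_z$ and $W=v\circ\Xi=\partial_t\Xi$. We work with Taylor series in $z$, truncated at an arbitrary order $m_*$. For such a series let
\[
\|g\|=\sum_{m\le m_*}R^m\sup_B\|g_m\|_{\cA(B)} .
\]
This is again an algebra norm. We extend $[\,\cdot\,]$ and $[\,\cdot\,]_*$ to series in the same way. The solution is smooth and $v$ vanishes at the separation points, so the truncated norms below are finite and continuous in $t$. No constant will depend on $m_*$.

If $|\partial_z^2g|\le1$ on $|z|\le R$, then $R^m|g_m|\le R^2/(m(m-1))$ for $m\ge2$. So Lemma~\ref{lem:Phi} and admissibility give $\|\Phi_z-\id\|+\|D\Phi_z-I\|\le CR$ and $\|\omega_k\circ\Phi_z\|\le C\epsilon$. Since $\min(\mu^4,m^{-2})\le\mu m^{-3/2}$, Proposition~\ref{prop:local} gives
\begin{equation}\label{eq:source}
[J_z\,\omega_k\circ\Phi_z]_*\le C_*\epsilon .
\end{equation}
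We argue by continuity in $t$, assuming that
\begin{equation}\label{eq:boot}
\|\Xi-\Phi_z\|+\|D\Xi-D\Phi_z\|+e^{\gamma k}|p_{k,t}-p_k|\le\epsilon^{2/3}.
\end{equation}
Then $\Xi$ and $D\Xi$ are within $CR$ of the identity. Analytic functions can be composed with $\Xi$ by summing their power series in the algebra.

\textbf{Step 1} (the real stream function). The map $G_{k,t}$ is bi-Lipschitz and preserves area. By \eqref{eq:source}, Lemma~\ref{lem:weighted} applies to $\psi_D$ in \eqref{eq:BS}. Then \eqref{eq:H} and \eqref{eq:Hminus} give
\begin{equation}\label{eq:Hbound}
\|H\|+|\partial_tp_{k,t}|\le C_*\epsilon e^{-\gamma k}.
\end{equation}
At a separation point, $\nabla\psi=0$. Let $P=c_1xy+c_2y^2$ be the quadratic part of $\psi$ there. Let $\chi_0$ be a smooth function of $n$ that equals $1$ for $n\le-2$ and $0$ for $n\ge-1$. Lemma~\ref{lem:weighted} and \eqref{eq:Hbound} yield
\begin{equation}\label{eq:real}
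|c_1|+|c_2|+[\nabla(\psi-\chi_0P)]\le C_*\epsilon .
\end{equation}

\textbf{Step 2} (the weak estimate). Let $\Psi=\psi\circ\Xi-\chi_0\,P\circ\Xi$ and $\tilde a=J_z\,D\Xi^{-1}(a\circ\Xi)D\Xi^{-T}$. Since $\det D\Xi=J_z$, a change of variables in \eqref{eq:BS} gives
\[
\dv(\tilde a\nabla\Psi)=J_z\,\omega_k\circ\Phi_z+J_z\big((\cL H)\circ\Xi-\chi_0\,(\cL P)\circ\Xi\big)+\mathcal R .
\]
The term $\mathcal R$ contains the derivatives of $\chi_0$. It is supported where $\mu\approx1$, so $[\mathcal R]_*\le C_*\epsilon$. The function $\cL H-\cL P$ vanishes at the separation point, because the vorticity does. Hence the middle term is bounded by $C_*\epsilon\rho$ for $n\le-2$, by $C_*\epsilon$ for $|n|\le2$, and by $C_*\epsilon e^{-\gamma k}$ for $n\ge0$. In each case it is at most $C_*\epsilon\mu$.

For $m\ge1$, the coefficient $\Psi_m$ vanishes on the walls, and its gradient vanishes to second order at the separation points. Lemma~\ref{lem:weighted} thus applies to $\Psi_m$ with $\mathbf b=0$ and $\mathbf B=0$. The coefficient $\Psi_0$ is controlled by \eqref{eq:real}. Write $\cL\Psi=\dv(\tilde a\nabla\Psi)+\dv((a-\tilde a)\nabla\Psi)$. The norm $\|a-\tilde a\|$ is bounded by $R$ times a constant independent of $R$, so the last term can be absorbed when $R$ is small. With \eqref{eq:source} we obtain
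\begin{equation}\label{eq:weak}
[\nabla\Psi]\le C_*\epsilon .
\end{equation}

\textbf{Step 3} (the Lipschitz estimate). By \eqref{eq:real} and \eqref{eq:weak}, $\sum R^m\sup_B\|W_m\|_{L^4(B)}\le C_*\epsilon$ in Whitney charts. Each $W_m$ is tangent to the wall. We have
\[
(Dv)\circ\Xi=DW\,D\Xi^{-1},\qquad (\mathcal Dv)\circ\Xi=\big(0,\ \omega_k\circ\Phi_z+(\cL H)\circ\Xi\big).
\]
So $\mathcal DW$ is the sum of a term of norm at most $C_*\epsilon$ and a linear expression in $(W,DW)$ with coefficients of size comparable to $R$. Apply Lemma~\ref{lem:divcurl} to each $W_m$ and absorb as before. This gives
\[
\|W\|+\|DW\|\le C_*\epsilon .
\]
Together with \eqref{eq:Hbound}, this improves the right side of \eqref{eq:boot} to $C_*\epsilon$. So all the estimates hold for $t\in[0,1]$.

Letting $m_*\to\infty$ shows that $G_{k,t}$ is analytic along the leaves and that $\Xi$ continues to $|z|<R$. We have proved (a), (b) and the first part of (c) in Definition~\ref{def:reg}, where (b) uses $W^{1,4}\subset C^{1/2}$. We have also bounded $\nabla v$. The bound on $p_{k+1}=F(p_{k,1})$ holds because $F$ contracts the wall by a factor close to $\Lambda^{-2}$ at the separation points.

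\textbf{Step 4} (the displacement). Work in the Whitney chart at $\xi$. Put $\tilde\psi=\psi-P$ if $n(\xi)<0$, and $\tilde\psi=\psi$ otherwise. Let $L_t$ be the flow of $\nabla^\perp P$ in the first case and the identity in the second. Then $L_1=L$, each $L_t$ is upper triangular, and
\begin{equation}\label{eq:disp}
\partial_t(L_t^{-1}\Xi)=L_t^{-1}\widetilde W,\qquad \widetilde W=(\nabla^\perp\tilde\psi)\circ\Xi .
\end{equation}
For $|z|<R$, the field $\widetilde W$ has $L^4$ norm at most $C_*\epsilon\mu$ by \eqref{eq:weak}, and Lipschitz norm at most $C_*\epsilon$. Hence $|\widetilde W|\le C_*\epsilon\sqrt\mu$. This controls the displacement in the logarithmic chart when $y\ge c\rho$.

Close to the wall we need an extra factor $\hat y=y/\rho$ in the normal component. The functions $\Xi^{(2)}$ and $\tilde\psi\circ\Xi-\text{const}$ vanish on the wall, where superscripts denote components. They are therefore bounded by $C\hat y$ and $C_*\epsilon\sqrt\mu\,\hat y$. For $|z|\le(1-\beta^2)R$, apply Cauchy's estimate in the identity
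\[
\widetilde W^{(2)}\,\partial_z\Xi^{(1)}=\widetilde W^{(1)}\,\partial_z\Xi^{(2)}+\partial_z(\tilde\psi\circ\Xi).
\]
Here $|\partial_z\Xi^{(1)}|\ge c$, by \eqref{eq:disp} and Cauchy's estimate. So $|\widetilde W^{(2)}|\le C_*\epsilon\sqrt\mu\,\beta^{-2}\hat y$. Integrating \eqref{eq:disp}, the displacement in the logarithmic chart is at most $C_*\epsilon\sqrt\mu\,\beta^{-2}$. Since $\eta\le\gamma/30$, this is at most $\sqrt\epsilon\,\beta^{11}$ for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Time $0$ is admissible and $p_0=0$. By Propositions~\ref{prop:step} and~\ref{prop:leaves} and induction, every time is admissible and every step is regular. Proposition~\ref{prop:step} and \eqref{eq:Hbound} give the bound on $\nabla(U-U_*)$. In particular, the particle maps over unit time intervals are uniformly bi-Lipschitz. So \eqref{eq:Hminus} gives the decay of $\|\omega(t)\|_{H^{-1}}$ for all real $t$. Finally, $\|U-U_*\|_{L^2}\le C_*\|\omega\|_{H^{-1}}$, and interpolation with the Lipschitz bound gives the decay in $L^\infty$.
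\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scalar}]
The case $\nu=0$ follows from \eqref{eq:Hminus}. For $\nu>0$ we use the argument of \cite{CZDE,FI}. The domain is transported by $U$, so the no-flux condition gives
\[
\tfrac{d}{dt}\|g\|_2^2=-2\nu\|\nabla g\|_2^2,\qquad \tfrac d{dt}\|\nabla g\|_2^2+2\nu\|\Delta g\|_2^2\le C_*\|\nabla g\|_2^2 .
\]
Let $\|g(t_0)\|_2=1$ and $T\ge1$, and put $\mathcal I=\nu\int_{t_0}^{t_0+T+2}\|\nabla g\|_2^2\le\frac12$. Choose times $t_1$ and $t_2$ in the first and last unit intervals of this range at which $\nu\|\nabla g\|_2^2\le\mathcal I$. Then $\nu^2\int_{t_1}^{t_2}\|\Delta g\|_2^2\le C_*\mathcal I$. So $g(t_2)$ is within $C_*\sqrt{\mathcal IT}$ in $L^2$ of the solution with $\nu=0$ started from $g(t_1)$. By the inviscid estimate,
\[
1-2\mathcal I\le\|g(t_2)\|_2^2\le C_*\sqrt{\mathcal IT}+C_*\nu^{-1}e^{-cT}.
\]
If $T$ is a large multiple of $|\log\nu|$, this forces $\mathcal I\ge1/(C_*T)$. Iteration proves the claim.
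\end{proof}

\appendix
\section{Proofs of the auxiliary lemmas}\label{app}

The first proof is in the spirit of Anders\'en--Lempert theory \cite{AL}. See \cite{GH} for Lagrangian control by potential flows with inflow.

\begin{proof}[Proof of Lemma~\ref{lem:protocol}]
The map $A$ preserves area, orientation and each component of $\partial\Omega$. It therefore extends to a compactly supported area-preserving diffeomorphism of $\R^2$. The group of such maps is connected \cite{Smale,Moser}, so the extension is the time-one map of a time-dependent Hamiltonian. On a large ball, approximate this Hamiltonian with many derivatives by one that is polynomial in space and piecewise constant in time.

For complex polynomials $Q_1,Q_2$ on $\R^2\cong\mathbb C$,
\[
\{\operatorname{Re}Q_1,\operatorname{Re}Q_2\}=\operatorname{Im}\big(Q_1'\overline{Q_2'}\big).
\]
So every real polynomial is a sum of Poisson brackets of harmonic polynomials. By the Trotter and commutator formulas, $A$ is approximated in $C^{l+4}(\overline\Omega)$ by a finite composition $\varphi$ of flows with harmonic polynomial stream functions. Each of these is a potential flow in the domain that it transports.

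The analytic domain $\varphi(\Omega)$ is $C^{l+4}$-close to $\Omega$, and corresponding boundary curves enclose equal areas. Write its boundary curves as graphs over those of $\Omega$ in analytic area-preserving collar coordinates, and shrink the graphs linearly to zero. The enclosed areas stay constant, so the Neumann problem defines a potential flow with this boundary motion. By Schauder estimates, this flow is small in $C^{l}$. It is uniformly analytic up to the boundary \cite{MN}. Concatenate all the flows, reparametrize time so that the result is smooth and lasts one unit, and extend the velocity periodically.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weighted}]
Split $\cL w$ by a partition of unity subordinate to Whitney balls $B_j$, with a bounded number of balls at each dyadic scale. Let $\rho_j$ and $\mu_j$ be the values of $\rho$ and $\mu$ on $B_j$, and let $w_j$ be the Dirichlet solution for the $j$th piece. Test functions vanish on the walls, so Poincar\'e's inequality bounds this piece by $C\mu_j\rho_j^{3/2}$ in $W^{-1,4}(\Sigma)$. Hence $\|\nabla w_j\|_{L^4(\Sigma)}\le C_*\mu_j\rho_j^{3/2}$. In particular, the $L^4$ average of $\nabla w_j$ on any Whitney ball with $\rho\ge c\rho_j$ is at most $C_*\mu_j\rho_j$.

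Fix a separation point. Within distance $c\rho_j$ of it we have $\cL w_j=0$, so boundary Schauder estimates give $|\nabla^{1+i}w_j|\le C_*\mu_j\rho_j^{1-i}$ for $i\le2$. The pieces located near other separation points are smooth here, with total size at most $C_*\sum\mu_j\rho_j\le C_*e^{-\gamma k}$. We count them as a single piece of unit scale.

Put $\mathbf b=\sum\nabla w_j(0)$ and $\mathbf B=\sum\nabla^2w_j(0)$. These satisfy the stated bounds. On a ball of scale $\rho$, the $L^4$ average that we must estimate is at most $C_*$ times
\[
\sum_{\rho_j\le\rho}\mu_j\rho_j+\sum_{\rho_j>\rho}\mu_j\rho\quad\text{if }n\ge0,\qquad
\sum_{\rho_j\le\rho}\mu_j\rho+\sum_{\rho_j>\rho}\mu_j\frac{\rho^2}{\rho_j}\quad\text{if }n<0 .
\]
As a function of $\rho$, the weight $\mu$ is proportional to $\rho^{\gamma\kappa}$ for $n<0$ and to $\rho^{-\gamma\kappa}$ for $n>0$, with $\gamma\kappa<1$. So all four sums are at most $C_*\rho\mu$. The last assertion holds because $\mu\to0$ at the separation point.
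\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:divcurl}]
The local $L^4$ estimate for the div--curl system $\mathcal D$, for fields tangent to the boundary, bounds $DW$ in $L^4$ on an intermediate ball. The componentwise derivative $XW$ is also tangent to the wall. Since $X$ is Lipschitz,
\[
|\mathcal D(XW)-X\mathcal DW|+|D(XW)-XDW|\le C_*(|DW|+|W|).
\]
A second application of the same estimate bounds $XW$ in $W^{1,4}(B)\subset L^\infty(B)$, and hence $XDW$ in $L^4(B)$. By ellipticity, the derivative of $W$ transverse to $X$ is determined by $XW$, $\mathcal DW$ and $W$. So $|DW|\le C_*(|XW|+|\mathcal DW|+|W|)$ pointwise.
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}\small
\bibitem{AL} E.~Anders\'en and L.~Lempert. On the group of holomorphic automorphisms of $\mathbb C^n$. \emph{Invent. Math.} 110, 1992.
\bibitem{AP} A.~Arroyo and E.~R. Pujals. $C^k$-robust transitivity for surfaces with boundary. arXiv:0904.2561.
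\bibitem{BBPS} J.~Bedrossian, A.~Blumenthal, and S.~Punshon-Smith. Almost-sure exponential mixing of passive scalars by the stochastic Navier--Stokes equations. \emph{Ann. Probab.} 50, 2022.
\bibitem{BM} J.~Bedrossian and N.~Masmoudi. Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations. \emph{Publ. Math. IH\'ES} 122, 2015.
\bibitem{Boy1} P.~Boyland. Dynamics of two-dimensional time-periodic Euler fluid flows. arXiv:math/0310058.
\bibitem{Boy2} P.~Boyland. Exponential growth in two-dimensional topological fluid dynamics. arXiv:1210.2697.
\bibitem{BAS} P.~Boyland, H.~Aref, and M.~Stremler. Topological fluid mechanics of stirring. \emph{J. Fluid Mech.} 403, 2000.
\bibitem{CHR} Y.~Chaubet, D.~Han-Kwan, and G.~Rivi\`ere. Nonlinear chaotic Vlasov equations. arXiv:2407.04426.
\bibitem{Chemin} J.-Y. Chemin. Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels. \emph{Ann. Sci. \'Ec. Norm. Sup.} 26, 1993.
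\bibitem{CZDE} M.~Coti Zelati, M.~G. Delgadino, and T.~M. Elgindi. On the relation between enhanced dissipation timescales and mixing rates. \emph{Comm. Pure Appl. Math.} 73, 2020.
\bibitem{DL} M.~Demers and C.~Liverani. Stability of statistical properties in two-dimensional piecewise hyperbolic maps. \emph{Trans. Amer. Math. Soc.} 360, 2008.
\bibitem{DR} J.~Duchon and R.~Robert. Global vortex sheet solutions of Euler equations in the plane. \emph{J. Differential Equations} 73, 1988.
\bibitem{ELM} T.~M. Elgindi, K.~Liss, and J.~C. Mattingly. Optimal enhanced dissipation and mixing for a time-periodic, Lipschitz velocity field on $\T^2$. \emph{Duke Math. J.} 174, 2025.
\bibitem{FI} Y.~Feng and G.~Iyer. Dissipation enhancement by mixing. \emph{Nonlinearity} 32, 2019.
\bibitem{GLM} V.~Gardner, K.~L. Liss, and J.~C. Mattingly. A pathwise approach to the enhanced dissipation of passive scalars advected by shear flows. arXiv:2410.05657.
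\bibitem{GH} O.~Glass and T.~Horsin. Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches. \emph{J. Math. Pures Appl.} 93, 2010.
\bibitem{GL} D.~Guo and X.~Luo. Inviscid damping without derivatives near Couette flow. arXiv:2608.24840.
\bibitem{HH} C.~He and L.~Hsiao. Two-dimensional Euler equations in a time dependent domain. \emph{J. Differential Equations} 163, 2000.
\bibitem{HIZ} S.~He, S.~Iyer, and W.~Zhao. Nonlinear inviscid damping of Couette flow with vorticity perturbations supported up to the boundary. arXiv:2610.29975.
\bibitem{IJ} A.~D. Ionescu and H.~Jia. Non-linear inviscid damping near monotonic shear flows. \emph{Acta Math.} 230, 2023.
\bibitem{JZ} N.~Jiang and W.~Zhang. A smooth autonomous flow with exponential mixing on the three-torus. arXiv:2610.15717.
\bibitem{LM} K.~L. Liss and J.~C. Mattingly. The Batchelor spectrum for a deterministically driven passive scalar. arXiv:2603.08904.
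\bibitem{MZ} N.~Masmoudi and W.~Zhao. Nonlinear inviscid damping for a class of monotone shear flows in a finite channel. \emph{Ann. of Math.} 199, 2024.
\bibitem{MN} C.~B. Morrey and L.~Nirenberg. On the analyticity of the solutions of linear elliptic systems of partial differential equations. \emph{Comm. Pure Appl. Math.} 10, 1957.
\bibitem{Moser} J.~Moser. On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.} 120, 1965.
\bibitem{Smale} S.~Smale. Diffeomorphisms of the 2-sphere. \emph{Proc. Amer. Math. Soc.} 10, 1959.
\end{thebibliography}
\end{document}
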